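\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\rd}{\mathrm{rd}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\eps}{\varepsilon}

\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{Corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem*{Remark}{Remark}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exem}[prop]{Example}

\begin{document}

\title[Rank gradient and $p$-ramified towers]{Rank gradient of pro-$p$ extensions of number fields and Iwasawa's conjecture for the maximal $p$-ramified tower}
\author{Claude}
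\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a totally imaginary number field containing $\mu_p$, with $r_2$ complex places. Iwasawa's conjecture $\mu=0$ says that the $p$-rank of the class group is $o(\text{degree})$ along the cyclotomic $\Z_p$-extension of $K$. We prove unconditionally that this estimate holds along the maximal $p$-ramified pro-$p$ extension of $K$. It follows from a bound on the rank gradient of an arbitrary finitely ramified pro-$p$ Galois group in terms of the places above $p$. For example, a free pro-$p$ extension of $K$ has rank at most $r_2+1$, as Leopoldt's conjecture predicts. For $p=2$ the results apply to every totally imaginary field.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a number field $K$ and a prime $p$. Two classical conjectures predict that unramified $p$-extensions are scarce.

$-$ The unramified Fontaine--Mazur conjecture \cite{FM} says that no infinite unramified extension of $K$ has a $p$-adic analytic Galois group. For $p=2$ and $K$ totally imaginary, Maire \cite{Maire} excludes uniform quotients in many cases, using the fact that a cup-square $x\cup x$ need not vanish.

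$-$ Iwasawa's conjecture says that the $\mu$-invariant of the cyclotomic $\Z_p$-extension of $K$ is zero. Ferrero and Washington \cite{FW} proved it for abelian fields. It is open in general, and it suffices to treat fields containing $\mu_{2p}$.

\medskip

In this work we use the non-vanishing of cup-squares, and its analogue for all primes and all exponents, to bound class groups in towers. Write $d_p\Cl_F$ for the $p$-rank of the class group of $F$. Iwasawa's conjecture has the following equivalent form (see \cite[\S 13.3]{Washington}).

\begin{conjecture}\label{conj}
Along the layers $F$ of the cyclotomic $\Z_p$-extension of $K$, one has $d_p\Cl_F=o([F:\Q])$.
\end{conjecture}

In general $p$-towers the rank can grow linearly with the degree. This happens in some non-cyclotomic $\Z_p$-extensions (Iwasawa \cite{Iwasawa}) and in some unramified towers (Hajir \cite{Hajir}).

Let $S$ be a finite set of finite places of $K$ containing those above $p$. Let $K_S$ be the maximal pro-$p$ extension of $K$ unramified outside $S$, and put $G_{K,S}=\Gal(K_S/K)$. The field $K_S$ contains all $\Z_p$-extensions of $K$ and its $p$-class field tower. When $\mu_{2p}\subset K$, Conjecture \ref{conj} implies that the rank is sublinear along $K_S/K$ (Remark \ref{implication}). Our first theorem proves this prediction.

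\begin{Theorem}\label{thA}
Let $K$ be totally imaginary and contain $\mu_p$. Let $K\subset K_1\subset K_2\subset\cdots$ be number fields with union $K_S$.
\begin{enumerate}
\item[$(i)$] One has $d_p\Cl_{K_n}=o([K_n:\Q])$. The minimal number of relations of $G_{K_n,S}$ is also $o([K_n:\Q])$.
\item[$(ii)$] If $(K_n)$ corresponds to the Frattini series of $G_{K,S}$, then both quantities are
$$O\Big([K_n:\Q]\,\frac{\log\log n}{\log n}\Big).$$
\end{enumerate}
\end{Theorem}

Part $(i)$ is the extremal case of a statement about all pro-$p$ extensions. For a finitely generated pro-$p$ group $G$, let $d(G)$ and $r(G)$ be its minimal numbers of generators and relations. Its \emph{rank gradient} is
$$\beta(G):=\inf_{U \text{ open in } G}\ \frac{d(U)}{[G:U]}.$$

\begin{Theorem}\label{thB}
Let $K$ be any number field, and let $L/K$ be a pro-$p$ extension ramified at finitely many places. Let $G$ be its Galois group and $D_v$ a decomposition group at $v$.
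\begin{enumerate}
\item[$(i)$] One has $\displaystyle \beta(G)\leq \sum_{v\mid p}\beta(D_v)$.
\item[$(ii)$] If $K$ is totally imaginary and contains $\mu_p$, then
$$\beta(G)\ \leq\ \frac12\sum_{v\mid p,\ \beta(D_v)>0}[K_v:\Q_p]\ \leq\ r_2(K),$$
and $\beta(G)=r_2(K)$ when $L=K_S$.
\end{enumerate}
\end{Theorem}

Part $(i)$ is of Fontaine--Mazur type: a Galois group can be large only because of the places above $p$. Here size is measured by the rank gradient, and no linearity is assumed. In particular, tame Galois groups have rank gradient zero.

Leopoldt's conjecture implies that a free pro-$p$ extension of $K$ has rank at most $r_2+1$; see Yamagishi \cite{Yamagishi}. For totally imaginary $K$, Waldschmidt's bound on the Leopoldt defect \cite{Waldschmidt} gives about $\frac32 r_2$. Theorem \ref{thB} gives the predicted value without transcendence theory.

\begin{Corollary}\label{cor1}
Let $K$ be totally imaginary and contain $\mu_p$. If $G$ is the Galois group of a finitely ramified pro-$p$ extension of $K$, then $d(G)-r(G)\leq r_2+1$. Every free pro-$p$ extension of $K$ has rank at most $r_2+1$.
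\end{Corollary}

Theorem \ref{thA} also gives an exact formula for subgroups.

\begin{Corollary}\label{cor2}
Let $K$ be totally imaginary and contain $\mu_p$. Every finitely generated closed subgroup $H\neq 1$ of $G_{K,S}$ is finitely presented, and $\beta(H)=d(H)-r(H)-1$. In particular $\beta(H)$ is an integer.
\end{Corollary}

\begin{Remark}
1) We prove neither Conjecture \ref{conj} nor the Fontaine--Mazur conjecture. The method needs unramified extensions of every layer, and it says nothing about a single $\Z_p$-extension. We also do not obtain Theorem \ref{thA} when $\mu_p\not\subset K$.

2) The closest earlier work is that of Hajir and Maire \cite{HM}, who consider the rank gradient of tame Galois groups. They observe that linear growth of the rank, combined with the usual bound for class numbers, bounds the mean exponent of the class groups. We use this observation, and show that a bounded mean exponent forces the normalized rank to fall in the next layer.

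3) For finitely presented abstract groups, related questions are studied by Lackenby \cite{Lackenby} and by Ershov and L\"uck \cite{EL}. For pro-$p$ groups, finiteness of all $U^{\ab}$ does not imply $\beta=0$, by the examples of Osin \cite{Osin} and Schlage-Puchta \cite{SP}. So the size of the class number matters, and not only its finiteness.
\end{Remark}

Section \ref{s1} collects the facts from class field theory. Section \ref{s2} proves a sharpened Schreier inequality, which is our main tool. Section \ref{s3} combines the two and proves the results above.

\medskip

\noindent{\bf Notations.}
\begin{enumerate}
\item[$-$] For a number field $F$, we write $h_F$ for its class number and $\rd_F=|\mathrm{disc}_F|^{1/[F:\Q]}$ for its root discriminant. The latter is unchanged in unramified extensions.
\item[$-$] For $F\supset K$, the set $S_F$ consists of the places above $S$. We abbreviate $G_{F,S_F}$ to $G_{F,S}$, and write $\Cl_{F,S}$ for the $S_F$-class group.
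\item[$-$] Subgroups are closed. We put $H^i(G)=H^i(G,\Fp)$, so that $d(G)=\dim H^1(G)$ and $r(G)=\dim H^2(G)$.
\end{enumerate}

\section{Class field theory: what we need}\label{s1}

\subsection{Abelian extensions and root discriminants}

\begin{lemm}\label{classnumber}
If $F$ has degree $n$, then $h_F\leq (2\,\rd_F)^n$.
\end{lemm}

\begin{proof}
We may assume $n\geq 2$. Every class contains an integral ideal of norm at most $M=\frac{n!}{n^n}(4/\pi)^{n/2}\rd_F^{n/2}$. There are at most $M^2\zeta_F(2)\leq M^2(\pi^2/6)^n$ such ideals. Since $n!/n^n\leq 2^{1-n}$, we get $h_F\leq 4(\pi/6)^n\rd_F^n$.
\end{proof}

\begin{prop}\label{abelian}
Let $F$ have degree $n$, and let $F'/F$ be a finite abelian extension with $\rd_{F'}\leq\delta$. Then $[F':F]\leq(2\delta)^{2n}$.
\end{prop}

\begin{proof}
Let $\mathfrak f$ be the finite part of the conductor of $F'/F$, and let $\mathfrak q\mid\mathfrak f$. The characters of $\Gal(F'/F)$ whose conductor has smaller $\mathfrak q$-exponent than $\mathfrak f$ form a proper subgroup. So at least half of the characters have the full exponent. By the conductor-discriminant formula, $\mathfrak f^{[F':F]}$ divides the square of the relative discriminant. Hence $N\mathfrak f\leq(\delta/\rd_F)^{2n}$. Finally $[F':F]\leq 2^nh_F\,N\mathfrak f$, and Lemma \ref{classnumber} applies.
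\end{proof}

\subsection{Generators, relations and reciprocity}\label{facts}

The following facts are standard; see \cite[Chapters VII, VIII and X]{NSW}. The Galois group of a finitely ramified pro-$p$ extension of a number field is finitely generated. So are its decomposition groups, and those at places not above $p$ need at most two generators.

Now let $F$ be totally imaginary and contain $\mu_p$.

\begin{enumerate}
\item[(C1)] By Kummer theory, $d(G_{F,S})=r_2(F)+|S_F|+d_p\Cl_{F,S}$.
\item[(C2)] The group $G_{F,S}$ has cohomological dimension at most $2$, and
$$1-d(G_{F,S})+r(G_{F,S})=-r_2(F).$$
\item[(C3)] For a finite place $w$, the space $H^1(F_w,\Fp)$ has dimension $2+[F_w:\Q_p]$ if $w\mid p$, and dimension $2$ otherwise. After a choice of isomorphism $\mu_p\simeq\Fp$ over $F$, the cup-product gives a non-degenerate bilinear form $\langle\ ,\ \rangle_w$ on it. Two unramified classes are orthogonal.
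\item[(C4)] For $x,y\in H^1(F,\Fp)$, one has $\sum_w\langle x_w,y_w\rangle_w=0$.
\end{enumerate}

\section{Rank gradient of pro-$p$ groups: what we need}\label{s2}

\subsection{Schreier's inequality}\label{schreier}

Let $G$ be a finitely generated pro-$p$ group. For open subgroups $V\subset U$, Schreier's inequality reads $d(V)-1\leq[U:V](d(U)-1)$. So $d(U)/[G:U]$ does not increase when $U$ shrinks. It therefore tends to $\beta(G)$ along every decreasing chain of open subgroups with trivial intersection. In particular $\beta(G)=0$ if the $d(U)$ are bounded, and this includes the case where $G$ is finite.

If $r(G)$ is finite, a subgroup of index $m$ has a presentation with $m(d(G)-1)+1$ generators and $m\,r(G)$ relations. Hence
\begin{equation}\label{deficiency}
\beta(G)\geq d(G)-r(G)-1.
\end{equation}

\subsection{Torsion improves Schreier's inequality}

We begin with a classical fact about transition determinants (see Wiebe \cite{Wiebe}).

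\begin{lemm}\label{wiebe}
Let $P=\Fp[[X_1,\dots,X_a]]$. Let $\rho=(\rho_{ij})$ be an $a\times a$ matrix over $P$ with $\sum_j\rho_{ij}X_j=X_i^{q_i}$ for all $i$, where $q_i\geq 1$. Then the monomial $\prod_iX_i^{q_i-1}$ has coefficient $1$ in $\det\rho$.
\end{lemm}

\begin{proof}
The exterior powers of $\rho$ and of $\mathrm{diag}(X_i^{q_i-1})$ define two morphisms from the Koszul complex of $(X_i^{q_i})_i$ to that of $(X_i)_i$. Both are the identity in degree $0$. The source is free and the target is a resolution, so they are homotopic. In degree $a$ this gives
$$\det\rho\equiv\prod_iX_i^{q_i-1}\pmod{(X_1^{q_1},\dots,X_a^{q_a})}.\qedhere$$
\end{proof}

\begin{prop}\label{drop}
Let $G$ be a finitely generated pro-$p$ group. Suppose that $G^{\ab}=A\times B$, where $A=\prod_{i=1}^a\Z/q_i\Z$ with $a\geq1$ and all $q_i>1$. Let $H$ be the kernel of $G\to A$. Then
$$d(H)-1\ \leq\ |A|\Big(d(G)-1-\sum_{i=1}^a\frac1{q_i}\Big).$$
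In particular, $d(H)/|A|\leq d(G)-\sum_i1/q_i$.
\end{prop}

\begin{proof}
Put $d=d(G)$ and $q=\max_iq_i$, and assume $q_1=q$. We first bound the space of cocycles of one generic module of dimension $q$. We then filter the regular representation of $A$ by copies of this module.

\emph{The relations.} Choose generators $x_1,\dots,x_d$ of $G$ such that, in $G^{\ab}$, the first $a$ are the standard generators of $A$ and the others generate $B$. Let $\mathcal F$ be the free pro-$p$ group on the $x_j$. For $i\leq a$ we have $x_i^{q_i}\in[G,G]$. So $G$ satisfies a relation $w_i=x_i^{q_i}c_i$ with $c_i\in[\mathcal F,\mathcal F]$.

The Fox derivatives of $w\in\mathcal F$ are defined by $w-1=\sum_j(\partial_jw)(x_j-1)$ in $\Fp[[\mathcal F]]$. Map this algebra to $P$ by $x_j\mapsto1+X_j$ for $j\leq a$, and $x_j\mapsto1$ for $j>a$. For $i,j\leq a$, let $\rho_{ij}$ be the image of $\partial_jw_i$. Since $P$ is commutative of characteristic $p$, the image of $w_i$ is $1+X_i^{q_i}$. Thus
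$$\sum_{j\leq a}\rho_{ij}X_j=X_i^{q_i},$$
and Lemma \ref{wiebe} applies to $\rho$.

\emph{A generic module.} Let $k=\Fp(\lambda_1,\dots,\lambda_a)$, where the $\lambda_i$ are indeterminates. Let $\tilde\rho$ be the matrix over $k[[T]]$ obtained from $\rho$ by the substitution $X_i=\lambda_iT^{q/q_i}$. Put $\nu=\sum_i(q-q/q_i)$. The coefficient of $T^\nu$ in $\det\tilde\rho$ is a polynomial in the $\lambda_i$. By Lemma \ref{wiebe} it contains the monomial $\prod_i\lambda_i^{q_i-1}$. So $\det\tilde\rho$ has $T$-adic valuation at most $\nu$.

The same substitution makes $V=k[T]/(T^q)$ a module over
$$k[A]=k[X_1,\dots,X_a]/(X_1^{q_1},\dots,X_a^{q_a}),$$
and hence a discrete $G$-module. By the theory of elementary divisors, the kernel of $\tilde\rho$ on $V^a$ has dimension at most $\nu$ over $k$.

A cocycle $f\in Z^1(G,V)$ is determined by the values $f(x_j)$. These satisfy
$$\sum_j(\partial_jw_i)f(x_j)=f(w_i)=0 \qquad (i\leq a).$$
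The cocycles vanishing at $x_{a+1},\dots,x_d$ form a subspace of codimension at most $(d-a)q$. By the last equation, this subspace embeds in the kernel of $\tilde\rho$ on $V^a$. Therefore
\begin{equation}\label{cocycles}
\dim_kZ^1(G,V)\leq(d-a)q+\nu=q\Big(d-\sum_i\frac1{q_i}\Big).
\end{equation}

\emph{The regular representation.} In $k[A]$, put $T=X_1/\lambda_1$ and $Y_i=X_i-\lambda_iT^{q/q_i}$ for $i\geq2$. Each $q_i$ is a power of $p$, so
$$k[A]=k[T,Y_2,\dots,Y_a]/(T^q,Y_2^{q_2},\dots,Y_a^{q_a}),$$
and $V=k[A]/(Y_2,\dots,Y_a)$. Filtering by the monomials in the $Y_i$ shows that $k[A]$ is an iterated extension of $|A|/q$ copies of $V$. The functor $Z^1(G,-)$ is left exact, so \eqref{cocycles} gives
$$\dim_kZ^1(G,k[A])\leq|A|\Big(d-\sum_i\frac1{q_i}\Big).$$
The coboundaries form a subspace of dimension $|A|-1$. By Shapiro's lemma the quotient is $H^1(H,k)$, of dimension $d(H)$. The result follows.
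\end{proof}

\begin{rema}
Equality holds for the free pro-$p$ product of the groups $\Z/q_i\Z$, by Kurosh's formula. For two generators, bounds of this kind go back to Blackburn \cite{Blackburn}.

When all $q_i$ equal $2$, the linear part of the identity $\sum_j\rho_{ij}X_j=X_i^2$ expresses that $x\cup x\neq0$ for a character $x$ that does not lift to $\Z/4\Z$. This is the phenomenon exploited in \cite{Maire}.
\end{rema}

\begin{coro}\label{criterion}
Let $G$ be a finitely generated pro-$p$ group. Suppose that there is a constant $C\geq1$ with $|U^{\ab}|\leq C^{[G:U]}$ for every open subgroup $U$. Then $\beta(G)=0$.
\end{coro}

\begin{proof}
Suppose that $\beta=\beta(G)>0$. Let $U$ have index $m$, and write $U^{\ab}=\prod_{i=1}^d\Z/q_i\Z$ with $d=d(U)\geq\beta m$. By the inequality of arithmetic and geometric means,
$$\frac1d\sum_i\frac1{q_i}\ \geq\ |U^{\ab}|^{-1/d}\ \geq\ C^{-1/\beta}.$$
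Apply Proposition \ref{drop} to $U$ and $H=[U,U]$. It gives
$$\beta\leq\frac{d(H)}{[G:H]}\leq\big(1-C^{-1/\beta}\big)\frac{d(U)}{m}.$$
Taking the infimum over $U$ yields $\beta\leq(1-C^{-1/\beta})\beta$, a contradiction.
\end{proof}

\section{Arithmetic consequences}\label{s3}

\subsection{The strategy}

The two previous sections apply directly when the root discriminant is bounded.

\begin{prop}\label{good}
Let $L/K$ be a finitely ramified pro-$p$ extension whose finite subextensions have root discriminant at most $\delta$. Then $\beta(\Gal(L/K))=0$.
\end{prop}

\begin{proof}
By Proposition \ref{abelian}, Corollary \ref{criterion} applies with $C=(2\delta)^{2[K:\Q]}$.
\end{proof}

In $K_S/K$ the root discriminant is unbounded and the abelianizations are infinite, so this argument fails. We proceed in two stages instead. We first go up the tower until the decomposition groups nearly attain their own rank gradients. We then continue only through extensions in which the ramified places split completely. In the second stage the local data and the root discriminant stay fixed, and Proposition \ref{good} makes the locally trivial classes negligible. It remains to count the other classes, and this is a local problem.

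\subsection{Local bounds for the rank gradient}

Let $L/K$ and $G$ be as in Theorem \ref{thB}. Let $\Sigma$ be the finite set of places of $K$ that are archimedean, above $p$, or ramified in $L$. For a finite subextension $F$ and a place $w$ of $F$, let $D_w\subset\Gal(L/F)$ be a decomposition group.

\begin{lemm}\label{layer}
Let $\eps>0$. There is an open subgroup $W$ of $G$, with index $m$ and fixed field $F$, such that:
\begin{enumerate}
\item[$(a)$] the kernel of $H^1(W)\to\prod_{w\in\Sigma_F}H^1(D_w)$ has dimension at most $\eps m$;
\item[$(b)$] for $v\in\Sigma$, one has $\sum_{w\mid v}d(D_w)\leq(\beta(D_v)+\eps)m$;
\item[$(c)$] if $v\in\Sigma$ and $D_v$ is infinite, then $F$ has at most $\eps m$ places above $v$.
\end{enumerate}
\end{lemm}

\begin{proof}
For an open normal subgroup $U$ of $G$, put $m_v=[D_v:U\cap D_v]$. By \S\ref{schreier}, we can choose $U$ so small that, for all $v\in\Sigma$,
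$$d(U\cap D_v)\leq(\beta(D_v)+\eps)\,m_v,\qquad\text{and}\qquad m_v\geq1/\eps\ \text{ if $D_v$ is infinite.}$$
Let $N\subset U$ be generated by all $G$-conjugates of the groups $U\cap D_v$, for $v\in\Sigma$. The extension $L^N/L^U$ is unramified everywhere, so $\beta(U/N)=0$ by Proposition \ref{good}. Choose an open subgroup $W$ with $N\subset W\subset U$ and $d(W/N)\leq\eps[U:W]$.

For $g\in G$ and $v\in\Sigma$ we have $W\cap gD_vg^{-1}=g(U\cap D_v)g^{-1}$. So every place $w\mid v$ of $F$ has local degree $m_v$ over $K$, and $D_w\simeq U\cap D_v$. There are $m/m_v$ such places. This gives $(b)$ and $(c)$.

A character in the kernel considered in $(a)$ vanishes on the decomposition group in $W$ of every place of $L$ above $\Sigma$. These groups generate $N$. So the kernel is $H^1(W/N)$, which gives $(a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
If $v\nmid p$, every open subgroup of $D_v$ has at most two generators, so $\beta(D_v)=0$. Take $W$, $m$ and $F$ as in Lemma \ref{layer}.

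$(i)$ By $(a)$ and $(b)$,
$$\beta(G)\leq\frac{d(W)}m\leq\sum_{v\mid p}\beta(D_v)+(|\Sigma|+1)\eps .$$
Now let $\eps\to0$.

$(ii)$ Let $\Sigma'$ be the set of $v\in\Sigma$ with $\beta(D_v)>0$. These places lie above $p$ and have infinite $D_v$. Let $E\subset H^1(W)$ be the space of characters that are locally trivial at all places above $\Sigma\smallsetminus\Sigma'$. By $(b)$, it has codimension at most $|\Sigma|\eps m$. Consider the localization map
$$E\longrightarrow\mathcal H:=\bigoplus_{w\in\Sigma'_F}H^1(F_w,\Fp).$$
Since $H^1(D_w)$ embeds in $H^1(F_w,\Fp)$, its kernel has dimension at most $\eps m$ by $(a)$.

Let $x,y\in E$. Outside $\Sigma_F$ both are unramified, and above $\Sigma\smallsetminus\Sigma'$ both are trivial. By (C3) and (C4),
$$\sum_{w\in\Sigma'_F}\langle x_w,y_w\rangle_w=0 .$$
Thus the image of $E$ is totally isotropic for a non-degenerate form on $\mathcal H$. By (C3) and $(c)$, its dimension is at most
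$$\frac12\dim\mathcal H=\frac m2\sum_{v\in\Sigma'}[K_v:\Q_p]+|\Sigma'_F|\ \leq\ \frac m2\sum_{v\in\Sigma'}[K_v:\Q_p]+|\Sigma|\eps m.$$
Adding the three contributions, we get
$$\beta(G)\leq\frac{d(W)}m\leq\frac12\sum_{v\in\Sigma'}[K_v:\Q_p]+(2|\Sigma|+1)\eps .$$
Let $\eps\to0$, and note that $\sum_{v\mid p}[K_v:\Q_p]=2r_2(K)$.

Finally let $L=K_S$. The open subgroups of $G$ are then the groups $G_{F,S}$, for $F/K$ finite inside $K_S$. By (C1), $d(G_{F,S})\geq[F:K]\,r_2(K)$. Hence $\beta(G)=r_2(K)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The first assertion follows from \eqref{deficiency} and Theorem \ref{thB}$(ii)$. For the second, it is enough to check that a free pro-$p$ extension is unramified outside $p$. For a finite place $v\nmid p$, the group $D_v$ is both free and metacyclic, so it is trivial or $\Z_p$. The only $\Z_p$-extension of $K_v$ is the unramified one.
\end{proof}

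\begin{exem}
Let $S$ be the set of places above $p$. If $K=\Q(\mu_p)$ with $p$ an odd regular prime, or if $K=\Q(i)$ and $p=2$, then (C1) and (C2) show that $G_{K,S}$ is free of rank $r_2+1$. So Corollary \ref{cor1} is sharp.
\end{exem}

\subsection{The maximal $S$-ramified tower}

From now on $K$ is totally imaginary and contains $\mu_p$.

\subsubsection{Class groups and relations}

For a finite extension $F/K$ inside $K_S$, put
$$e(F):=d(G_{F,S})-r_2(F).$$
By (C1) and (C2),
\begin{equation}\label{e}
d_p\Cl_F\ \leq\ d_p\Cl_{F,S}+|S_F|\ =\ e(F)\ =\ r(G_{F,S})+1 .
\end{equation}
By \S\ref{schreier}, the ratio $e(F)/[F:K]$ does not increase when $F$ grows. Along any tower with union $K_S$ it tends to $\beta(G_{K,S})-r_2(K)$.

\begin{proof}[Proof of Theorem \ref{thA}]
$(i)$ By Theorem \ref{thB}$(ii)$ this limit is zero. Now use \eqref{e}.

$(ii)$ The constants $c_1,c_2,c_3$ below depend only on $K$, $S$ and $p$. Let $0<\eps\leq1/2$, and let $s$ be the least integer with $p^s\geq1/\eps$. Let $F_0$ be the $s$-th layer of the cyclotomic $\Z_p$-extension of $K$. Then $F_0\subset K_s$. Finite places are finitely decomposed in the cyclotomic tower, so $|S_{F_0}|\leq c_1$. The root discriminant is submultiplicative in composita, and that of $\Q(\mu_{p^t})$ is at most $p^t$. Hence
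$$C:=2\,\rd_{F_0}\leq c_2/\eps .$$
Put $q=C^{2/\eps}$.

For a finite unramified extension $F/F_0$ inside $K_S$, put $y(F)=d_p\Cl_F/[F:\Q]$. Lemma \ref{classnumber} gives $h_F\leq C^{[F:\Q]}$, so $y(F)\leq\log_2C$. Suppose that $y(F)>\eps$. Then at least half of the cyclic factors of the $p$-class group of $F$ have order at most $q$, since otherwise $h_F>q^{\eps[F:\Q]/2}=C^{[F:\Q]}$.

Let $A$ be the product of these factors, and apply Proposition \ref{drop} to the Galois group of the $p$-class field tower of $F$. We obtain an unramified abelian $p$-extension $F'/F$, of exponent at most $q$, with
$$y(F')\leq\Big(1-\frac1{2q}\Big)y(F).$$

Start from $F_0$, and repeat this step as long as $y>\eps$. Since $y(F_0)/\eps\leq q$, the process stops after at most $2q\log q+1\leq2q^2$ steps. If $F\subset K_j$ and $F'/F$ has exponent $p^t$, then $F'\subset K_{j+t}$, and here $t\leq q$. So the final field $F$ lies in $K_n$ as soon as $n\geq s+2q^3$. For such $n$, \eqref{e} and monotonicity give
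$$\frac{e(K_n)}{[K_n:\Q]}\leq\frac{e(F)}{[F:\Q]}\leq y(F)+\frac{|S_{F_0}|}{[F_0:\Q]}\leq(1+c_1)\eps .$$

Finally, $\log(s+2q^3)\leq c_3\,\eps^{-1}\log(1/\eps)$. For large $n$ we may therefore take $\eps=c_3\log\log n/\log n$. We conclude by \eqref{e}.
\end{proof}

\begin{rema}\label{implication}
By \eqref{e}, Conjecture \ref{conj} for $K$ says exactly that $e(F)/[F:K]$ already tends to $0$ along the cyclotomic $\Z_p$-extension. By monotonicity it implies Theorem \ref{thA}$(i)$.
\end{rema}

The quantity $e(F)$ controls other invariants as well.

\begin{coro}
In the situation of Theorem \ref{thA}, the following are $o([K_n:\Q])$:
\begin{enumerate}
\item[$(i)$] the $p$-rank of the torsion subgroup of $G_{K_n,S}^{\ab}$;
\item[$(ii)$] the maximum, over all $\Z_p$-extensions of $K_n$, of the $\Fp[[T]]$-rank of $X/pX$, where $X$ is the unramified Iwasawa module.
\end{enumerate}
\end{coro}

\begin{proof}
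$(i)$ The $\Z_p$-rank of $G_{K_n,S}^{\ab}$ is at least $r_2(K_n)+1$ by (C2). So the torsion subgroup has $p$-rank less than $e(K_n)$.

$(ii)$ If $X/pX$ has rank $t$, the class group of the $j$-th layer has $p$-rank at least $tp^j-O(1)$; see \cite[\S13.3]{Washington}. This layer lies in $K_S$, so the same $p$-rank is at most $p^je(K_n)$. Hence $t\leq e(K_n)$.
\end{proof}

\subsubsection{Finitely generated subgroups}

For abstract groups of dimension two, Jaikin-Zapirain and Linton \cite{JL} deduce finiteness properties of subgroups from the vanishing of the second $L^2$-Betti number. We follow this idea, with Theorem \ref{thA} as the vanishing statement.

\begin{proof}[Proof of Corollary \ref{cor2}]
By (C2), every subgroup of $G_{K,S}$ has cohomological dimension at most $2$. In particular $H$ is infinite. Recall that $H^2(H)=\varinjlim H^2(W)$, where $W$ runs over the open subgroups containing $H$. For each such $W$, Theorem \ref{thA} gives
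\begin{equation}\label{b2}
r(U)/[W:U]\longrightarrow0
\end{equation}
as $U$ runs through a decreasing chain of open normal subgroups of $W$ with trivial intersection.

We first show that $r(H)\leq d(H)$. Let $t\leq r(H)$ be an integer, and choose $W$ such that the restriction $H^2(W)\to H^2(H)$ has rank at least $t$. Let $P_\bullet$ and $Q_\bullet$ be the minimal free resolutions of $\Fp$ over $\Fp[[H]]$ and $\Fp[[W]]$. Let $\varphi:P_\bullet\to Q_\bullet$ be an $H$-linear map lifting the identity. It induces the restriction map, so there are $z_1,\dots,z_t\in P_2$ whose images are part of a basis of $Q_2$.

Take $M=\Fp[W/U]$. The map
$$\mathrm{Hom}_W(Q_2,M)\to M^t,\qquad f\mapsto\big(f\varphi(z_i)\big)_i,$$
is surjective. The image of a coboundary $g\circ\partial$ depends only on $g\varphi\in\mathrm{Hom}_H(P_1,M)\simeq M^{d(H)}$. Since $Q_3=0$, we deduce that
$$r(U)=\dim H^2(W,M)\geq(t-d(H))\,[W:U].$$
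By \eqref{b2}, $t\leq d(H)$. So $H$ is finitely presented.

We can now choose $W$ such that $H^2(W)\to H^2(H)$ is surjective. The functor $H^2$ is right exact for both groups. By induction on the length, $H^2(W,M)\to H^2(H,M)$ is surjective for every finite $\Fp[[W]]$-module $M$.

Take again $M=\Fp[W/U]$, and put $V=H\cap U$. As an $H$-module, $M$ is a sum of $[W:HU]$ copies of $\Fp[H/V]$. Therefore $[W:HU]\,r(V)\leq r(U)$, that is,
$$\frac{r(V)}{[H:V]}\leq\frac{r(U)}{[W:U]}\longrightarrow0 .$$
The Euler characteristic is multiplicative, so
$$1-d(V)+r(V)=[H:V]\big(1-d(H)+r(H)\big).$$
Divide by $[H:V]$ and pass to the limit. This gives $\beta(H)=d(H)-r(H)-1$.
\end{proof}

\end{document}
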